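\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf Donaldson's iteration on Fano manifolds\\ and a quantized Hamilton--Tian theorem}
\author{Claude}
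\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on every Fano manifold, Donaldson's anticanonical iteration at a large and divisible level converges to a quantized Kähler-Ricci soliton on a possibly singular Fano variety. This variety depends neither on the initial metric nor on the level, and it degenerates further to the limit of the Kähler-Ricci flow. The proof combines a monotone entropy for the iteration with a boundedness theorem for Fano varieties that uses a single level. We also deduce that anticanonically balanced embeddings form a compact set, whose quotient by the unitary group is a projective moduli space.
\end{abstract}

\section{Introduction}

This paper determines the long time behaviour of the iteration introduced by Donaldson in \cite[\S\,2.2.2]{Don09} on an arbitrary Fano manifold, without any stability assumption.

A \emph{$\Q$-Fano variety} is a normal complex projective variety $Y$ with klt singularities and $-K_Y$ ample. We write $R_p(Y):=H^0(Y,-pK_Y)$, and we fix throughout the dimension $n$ and the Hilbert function $N_p=\dim R_p(Y)$. When $-pK_Y$ is very ample, a basis $s_1,\dots,s_N$ of $R_p(Y)$, with $N=N_p$, embeds $Y$ in $\PP^{N-1}$. Let $Z_p$ be the subset of the Hilbert scheme formed by all subvarieties obtained in this way. The expression $(\sum_j|s_j|^2)^{-1/p}$ is a volume form of finite mass on the regular part of $Y$. Writing $\nu_Y$ for the associated probability measure, we set
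\begin{equation}\label{mudef}
\mu(Y):=\int_Y\frac{xx^*}{|x|^2}\,d\nu_Y(x)\qquad\text{and}\qquad
\TT(Y):=\big(N\mu(Y)\big)^{-1/2}\cdot Y\,.
\end{equation}
The matrix $\mu(Y)$ is positive definite of trace $1$. The map $\TT:Z_p\to Z_p$ replaces the basis by an $L^2$-orthonormal one, and is \emph{Donaldson's iteration}.

We call $Y\in Z_p$ \emph{anticanonically balanced} if $\mu(Y)={\rm Id}/N$, and \emph{anticanonically balanced relative to} $\xi$ if the Hermitian matrix $-p\log\mu(Y)$ generates a vector field $\xi$ tangent to $Y$. The latter are the fixed points of $\TT$. For smooth $Y$, and up to the sign of $\xi$, their Fubini-Study metrics are the quantized Kähler-Ricci solitons of \cite{BW14,Ioo22}.

Donaldson proposed $\TT$ as a finite dimensional model for the Kähler-Ricci flow. By the solution of the Hamilton--Tian conjecture \cite{Bam18,CW20}, this flow converges on any Fano manifold $X$ to a Kähler-Ricci soliton on a $\Q$-Fano variety $X_\infty$. The variety $X_\infty$ is a degeneration of $X$ depending only on $X$ \cite{CSW18,DS20,HL24}, and it is defined for any $\Q$-Fano variety \cite{BLXZ23}. Our main result, proved in Section \ref{proofsec}, is the counterpart of this picture for $\TT$.

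\begin{theorem}\label{mainth}
Let $X$ be a $\Q$-Fano variety. There exist $k\geq1$, a special degeneration $X^\flat$ of $X$ and a torus $T$ of automorphisms of $X^\flat$ such that the following holds for all large multiples $p$ of $k$.
\begin{itemize}
\item[(i)] There is an embedding $X_p\in Z_p$ of $X^\flat$, anticanonically balanced relative to some $\xi_p\in\Lie T$, such that for every embedding of $X$ by a basis of $R_p(X)$,
\[
\TT^m(X)\xrightarrow{\,m\to+\infty\,}X_p
\]
in the Hilbert scheme modulo the unitary group.
\item[(ii)] The vector field $\xi_p$ is given by a convergent power series in $1/p$. If $\xi_\infty$ is its constant term, then $(X^\flat,\xi_\infty)$ is K-semistable and its K-polystable degeneration is $X_\infty$.
\end{itemize}
\end{theorem}

In particular, the iterates never collapse or become reducible, and their limit has klt singularities. Their Fubini-Study metrics converge smoothly on the regular part of the limit, and their anticanonical measures converge weakly.

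The earlier convergence results assume that a limit exists on $X$ itself. Berman \cite{Ber13} and Berman and Witt Nyström \cite{BW14} showed that the iteration converges, modulo automorphisms, when it has a fixed point on $X$. Such fixed points were produced from a Kähler-Einstein metric or a Kähler-Ricci soliton in \cite{BBGZ13,BW14,Tak15}, and Ioos \cite{Ioo22} proved that they approximate any soliton smoothly as $p\to+\infty$. Algebraic criteria for balanced metrics at a given level appear in \cite{Has23,RTZ21,ST19}. For general $X$, Berman \cite{Ber13} recovered the Kähler-Ricci flow from $\TT$ on bounded time intervals. The closest work to ours is that of Hisamoto \cite{His}, who introduced a quantized flow, its entropy and a finite dimensional optimal destabilizer. To our knowledge, the singularities of the limit and its dependence on $p$ had not been controlled.

Theorem \ref{mainth} also shows that the existence of quantized solitons stabilizes.

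\begin{cor}\label{corintro}
For $p$ as in Theorem \ref{mainth}, $X$ has a relative anticanonically balanced embedding in $Z_p$ if and only if $X\simeq X^\flat$. This condition does not depend on $p$. It holds if $X$ carries a Kähler-Ricci soliton, and it implies that $(X,\xi_\infty)$ is K-semistable.
\end{cor}

One motivation for balanced metrics is the construction of compact moduli spaces. For Chow stability and the usual balanced metrics, this cannot be done independently of the level in general, by examples of Wang and Xu \cite{WX14} among canonically polarized varieties. For anticanonically balanced metrics, it can.

\begin{theorem}\label{modth}
Given the Hilbert function, there exists $k\geq 1$ such that for all large multiples $p$ of $k$, the anticanonically balanced points of $Z_p$ form a compact set of K-semistable varieties. Its quotient by the unitary group is homeomorphic to a reduced projective scheme $M$ independent of $p$. There is a natural morphism from $M$ to the reduced K-moduli space, which is an isomorphism over the K-stable locus.
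\end{theorem}

The compactness statement is a finite dimensional analogue of the theorem of Donaldson and Sun \cite{DS14}. Our results have two limitations. They require $p$ to be divisible, and they say nothing about the limit as $p\to+\infty$ of the balanced \emph{metrics} on $X^\flat$, beyond the case treated in \cite{Ioo22}.

The map $\mu$ resembles a moment map, and for a genuine moment map on a projective variety, the analogue of (i) goes back to Kirwan and Ness (see \cite{GRS21}). Here $\mu$ is only defined on the non-compact set $Z_p$, and the difficulty is to prevent the iterates from leaving it.

In Section \ref{entsec}, we show that an entropy decreases along the iteration to the optimal value of a functional on valuations. Dualities of this type appear in \cite{His}, and for convex functions on Hadamard manifolds in \cite{HS24}. Section \ref{degsec} contains the two main points. The first is that the optimal valuation at level $p$ has a finitely generated graded ring. We follow the method of \cite{BLXZ23,LXZ22}, which tests the valuation against divisors of all degrees. Only degrees up to $p$ are available to us, and we observe that the bounded complements of \cite{Bir19,BLX22} make them sufficient. The second point is that the resulting degenerations are bounded independently of $p$. This rests on Proposition \ref{bounded}, a version of Jiang's theorem \cite{Jia20} with a hypothesis at a single level. In Section \ref{futsec}, we let $p$ vary, using the finiteness arguments familiar from the variation of GIT quotients.

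\section{Setting}

\subsection{Valuations and degenerations}

Let $Y$ be a $\Q$-Fano variety. We refer to \cite{Xu25} for the background of this Section. Valuations are real valuations $v$ on $Y$ with finite log discrepancy $A(v)$, the trivial one included. Each of them filters $R_p(Y)$. A basis is \emph{adapted} to a filtration if every step is spanned by part of it. Any two filtrations have a common adapted basis. For a basis adapted to $v$, set
\begin{equation}\label{Hpdef}
S_p(v):=\frac1{pN}\sum_{j=1}^Nv(s_j)\,,\qquad
H_p(v):=A(v)+\log\Big(\frac1N\sum_{j=1}^Ne^{-v(s_j)/p}\Big)\,.
\end{equation}
These converge to limits $S(v)$ and $H(v)$ as $p\to+\infty$. We write $\delta_p(Y):=\inf A/S_p$. The variety $Y$ is K-semistable if and only if $A\geq S$, and then Jensen's inequality gives $H(v)>0$ for non-trivial $v$.

A quasi-monomial valuation $v$ is \emph{special} if $\gr_v\bigoplus_mR_m(Y)$ is finitely generated with klt Proj, denoted by $Y_v$. Then $Y_v$ is $\Q$-Fano and $R_m(Y_v)=\gr_vR_m(Y)$ for all $m$. The grading defines a vector field on $Y_v$, whose canonical lift acts on $R_m(Y_v)$ with weights $v(s_j)-mA(v)$.

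A \emph{complement} is an effective divisor $D\sim_{\mathbb R}-K_Y$ with $(Y,D)$ log canonical (lc), and $v$ is an \emph{lc place} of $D$ if $A(v)=v(D)$. We use the following known results.

\begin{theorem}\label{known}
\begin{itemize}
\item[(a)] {\rm\cite[Th.\,4.2]{LXZ22}} Let $v$ be monomial on a log smooth model $(Y',E)$ of $Y$. Assume that $v$ is an lc place of a $\Q$-complement whose strict transform is larger than an effective ample $\Q$-divisor containing no stratum of $E$. Then $v$ is special.
\item[(b)] If $v$ is special and is an lc place of a complement $\frac1p\sum w_j\dv(s_j)$, then the initial terms $\bar s_j$ define a complement $\frac1p\sum w_j\dv(\bar s_j)$ on $Y_v$.
\item[(c)] {\rm\cite[Th.\,1.7]{Bir19}, \cite[Th.\,3.5]{BLX22}} There is $I=I(n)$ such that any lc place of a $\Q$-complement is an lc place of a complement $D$ with $ID\in|-IK_Y|$. We call such a $D$ an $I$-complement.
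\end{itemize}
\end{theorem}

For divisorial $v$, part (b) is adjunction on the test configuration, which is crepant to the product one. The general case follows by rational perturbation \cite[Lem.\,2.10]{LXZ22}. Part (c) is stated in \cite{BLX22} for one divisor. The same proof applies after extracting the finitely many lc places with respect to which $v$ is monomial.

\begin{theorem}\label{Birkar}
{\rm\cite[Prop.\,7.13]{Bir19}} Fix $n,m,V$ and a sequence of numbers $t_l>0$. Consider the $\Q$-Fano varieties $Y$ of dimension $n$ and volume at most $V$ which have an $m$-complement, such that $|-mK_Y|$ defines a birational map and $(Y,t_lD)$ is klt for all $l$ and all $D\in|-lK_Y|$. They form a bounded family.
\end{theorem}

\begin{theorem}\label{twostep}
{\rm\cite{BLXZ23,HL24,LWX21}} The functional $H$ has a unique minimizer $v_\infty$, which is special. The induced pair $(Y_{v_\infty},\xi_\infty)$ is K-semistable and has a unique K-polystable degeneration $Y_\infty$. If an equivariant special test configuration of $(Y_{v_\infty},\xi_\infty)$ has vanishing modified Futaki invariant, then its central fibre is K-semistable, with K-polystable degeneration $Y_\infty$.
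\end{theorem}

\subsection{Anticanonical measures}

Fix $p$, and write $Z:=Z_p$, $G:={\rm GL}_N(\mathbb C)$ and $U:={\rm U}(N)$. The set $Z$ is $G$-invariant and locally closed in the Hilbert scheme. Indeed, normality is open, the condition $-pK_Y\sim\mathcal O(1)$ is closed among normal fibres, and the other conditions are then open. We give $Z$ its reduced structure and its classical topology.

\begin{lem}\label{cont}
The measure $\nu_Y$, and hence $\mu(Y)$, depends continuously on $Y\in Z$.
\end{lem}
\begin{proof}
Let $f:\cY\to Z$ be the universal family, and let the ideal $\fg$ cut out the points where $f$ is not smooth. Locally over $Z$, the forms $(\sum|s_j|^2)^{-1/p}$ can be normalized to vary continuously away from $V(\fg)$. It suffices to bound their integrals against $|\fg|^{-2\eps}$ locally uniformly for some $\eps>0$, as no mass can then accumulate on $V(\fg)$. By Fatou's lemma, a bound over a dense open subset is enough, and we may change base by a proper surjective map. By \cite[Th.\,2.1]{AK00}, we can thus assume that the base is smooth with a normal crossing divisor $\Delta$, and that a log resolution of $\fg$ is toroidal over it.

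In a toric chart of this resolution, let $A_i$ be the log discrepancy of the boundary divisor $\{z_i=0\}$ with respect to $(\cY,f^*\Delta+\eps\fg)$, and set $x_i:=-\log|z_i|^2$. The invertible toric coordinates stay bounded. Up to a constant, the fibre integral is thus at most the integral of $\exp(-\sum A_ix_i)$ over the part $x_i\geq0$ of a fibre of the linear map $\Phi$ induced by $f$ on logarithmic coordinates.

For small $\eps$, the fibres $(Y,2\eps\fg)$ are klt, so $(\cY,f^*\Delta+2\eps\fg)$ is lc by inversion of adjunction. Hence $A_i\geq0$, and the lc places of $(\cY,f^*\Delta+\eps\fg)$ are not centered in $V(\fg)$. They are therefore monomial with respect to $f^*\Delta$, and determined by their restrictions to the base. This means that $\Phi$ is injective on the span of the coordinates with $A_i=0$. The integrand then decays exponentially along the fibres of $\Phi$, and the integral is bounded independently of the fibre.
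\end{proof}

\subsection{Energy functional}

For $Y\in Z$ and $g\in G$, set
\begin{equation}\label{Psidef}
\Psi_Y(g):=-p\log\int_Y\Big(\frac{|gx|^2}{|x|^2}\Big)^{-1/p}d\nu_Y(x)\,.
\end{equation}
Then $\Psi_Y(g'g)=\Psi_Y(g)+\Psi_{gY}(g')$, and $\Psi_Y$ vanishes on $U$. For a Hermitian matrix $B$,
\begin{equation}\label{dPsi}
\frac d{dt}\Psi_Y(e^{tB/2})=\Tr\big[\mu(e^{tB/2}Y)B\big]\,.
\end{equation}
We say that $B$ \emph{fixes} $Y$ if its vector field is tangent to $Y$.

\begin{prop}\label{convex}
The function $t\mapsto\Psi_Y(e^{tB/2})$ is affine if $B$ fixes $Y$, and strictly convex otherwise.
\end{prop}
\begin{proof}
The first case follows from the cocycle relation. In general, $\phi_t:=\frac1p\log|e^{tB/2}s|^2$ is a subgeodesic of metrics on $-K_Y$, so $-\log\int e^{-\phi_t}$ is convex by Berndtsson's theorem \cite{Ber15}, \cite[App.\,C]{BBEGZ19}. Assume that $B$ is not tangent to $Y$ at a regular point $y_0$. Then $(y,\tau)\mapsto e^{\tau B/2}y$ is an immersion at $(y_0,\tau)$, so $\phi_{{\rm Re}\,\tau}(y)$ is strictly plurisubharmonic there. Given an interval, we can add to $\phi_t$ a small non-negative bump supported near $y_0$ and the midpoint, and still have a subgeodesic. If the function were affine on the interval, the new one would not be convex.
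\end{proof}

Choose unitary coordinates in which $B={\rm diag}(b_j)$. Then $B$ filters $R_p(Y)$ by the spans of the $s_j$ with $b_j\geq\lambda$. Let $P_B\subset G$ be the group of matrices with $g_{ij}=0$ whenever $b_j<b_i$. The bases $gs$ with $g\in P_B$ are said to be \emph{adapted to} $B$. We have $G=UP_B$. Let $L_B$ be the centralizer of $B$, and let $\lim_BY$ be the limit of $e^{tB/2}Y$ in the Hilbert scheme as $t\to+\infty$. For $g\in P_B$, we have $\lim_B(gY)\in L_B\cdot\lim_BY$.

Write $\ell_Y(B)$ for the limit of \eqref{dPsi} as $t\to+\infty$. By Proposition \ref{convex}, $\ell_Y$ is convex on any space of commuting Hermitian matrices, and $\Tr[\mu(Y)B]\leq\ell_Y(B)$. By Lemma \ref{cont},
\begin{equation}\label{slopelim}
\ell_Y(B)=\Tr[\mu(W)B]\qquad\text{whenever}\quad W={\lim}_BY\in Z\,.
\end{equation}
The following formula is standard (compare \cite{RTZ21}).

\begin{prop}\label{slope}
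We have
\[
\ell_Y(B)=\min_v\Big(A(v)+\max_j\big(b_j-v(s_j)/p\big)\Big)\,.
\]
In particular, $\ell_{gY}(B)=\ell_Y(B)$ for $g\in P_B$.
\end{prop}
\begin{proof}
Take a log resolution of $\sum\dv(s_j)$. In a coordinate polydisc, set $x_i:=-\log|z_i|^2$, and let $v_x$ be the monomial valuation with weights $x$. The integral of $(\sum e^{tb_j}|s_j|^2)^{-1/p}$ is comparable to that of
\[
\exp\Big(-A(v_x)-\frac1p\max_j\big(tb_j-v_x(s_j)\big)\Big)
\]
over $x\geq0$. The exponent is piecewise linear and proper, so Laplace's method gives the formula with the minimum over the valuations $v=pv_x/t$. Retracting any other valuation to a monomial one preserves each $v(s_j)$ and does not increase $A(v)$. Finally, the maximum over $j$ only depends on the filtration defined by $B$.
\end{proof}

\section{Entropy}\label{entsec}

In this Section, the level $p$ is fixed and $Y\in Z$ is arbitrary.

\subsection{Monotonicity}

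For a Hermitian matrix $B$, set $\Lambda(B):=\log(\Tr[e^{-B}]/N)$. Define the \emph{entropy} of $Y$ by
\[
\Ent(Y):=\Tr\big[\mu(Y)\log(N\mu(Y))\big]\,.
\]
The positivity of the relative entropy of density matrices reads
\begin{equation}\label{Klein}
\Ent(Y)+\Tr[\mu(Y)B]+\Lambda(B)\geq0\,,
\end{equation}
with equality if and only if $\mu(Y)=e^{-B}/\Tr[e^{-B}]$. Now set
\begin{equation}\label{epdef}
e_p(Y):=-\inf_vH_p(v)=-\inf_B\big(\ell_Y(B)+\Lambda(B)\big)\geq0\,.
\end{equation}
The two infima agree by Proposition \ref{slope}. Indeed, given $v$, we can take $b_j=v(s_j)/p$ in an orthonormal adapted basis. Given $B$, we add a constant so that the maximum over $j$ vanishes at a valuation $v$ computing $\ell_Y(B)$, and then $H_p(v)\leq\ell_Y(B)+\Lambda(B)$. Thus $e_p(Y)$ does not depend on the embedding, and \eqref{Klein} gives $\Ent(Y)\geq e_p(Y)$. We call $B_0$ \emph{optimal} for $Y$ if it attains the second infimum.

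\begin{prop}\label{monotone}
The sequence $\Ent(\TT^m(Y))$ decreases to $e_p(Y)$, and an optimal matrix exists.
\end{prop}
\begin{proof}
Set $g:=(N\mu(Y))^{-1/2}$. For any Hermitian $B$, convexity and Jensen's inequality give
\[
\Psi_Y(g)+\Tr[\mu(gY)B]\leq\Psi_Y(e^{B/2}g)\leq\log\Tr[e^Bg\mu(Y)g]=\log(\Tr[e^B]/N)\,.
\]
Take $B=\log(N\mu(gY))$, and use also convexity at $Y$ in the direction $-\log(N\mu(Y))$. We get
\begin{equation}\label{sandwich}
\Ent(\TT(Y))\leq-\Psi_Y(g)\leq\Ent(Y)\,.
\end{equation}
So the sequence decreases to a limit $e\geq e_p(Y)$.

Let $g_m$ be the product of the first $m$ steps, and write $g_m^*g_m=e^{mB_m}$. Then \eqref{sandwich} gives $\Psi_Y(e^{mB_m/2})\leq-me$. Each step has the form $e^{C/2}$ with $\Lambda(C)=0$. By Horn's inequalities, the spectrum of $mB_m$ is majorized by the sum of the ordered spectra of these matrices $C$. As $\Lambda$ is a symmetric convex function of the spectrum, this gives $\Lambda(B_m)\leq0$. In particular $B_m\geq-\log N$. Since $\Tr[\mu(Y)B_m]\leq0$ and $\mu(Y)$ is positive definite, the sequence $B_m$ is bounded.

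By convexity, $\Psi_Y(e^{tB_m/2})\leq-te$ for $0\leq t\leq m$. Any limit point $B_0$ thus satisfies $\ell_Y(B_0)+\Lambda(B_0)\leq-e$. Hence $e=e_p(Y)$ and $B_0$ is optimal.
\end{proof}

The next Lemma will be used to identify limit points.

\begin{lem}\label{absorb}
Let $Y_j\to Y$ in $Z$, and assume that $\ell_{Y_j}(B)\leq\Tr[\mu(Y)B]$ for all $j$. Then $\lim_BY_j\to Y$.
\end{lem}
\begin{proof}
For any $t_j\geq0$, the number $\Tr[\mu(e^{t_jB/2}Y_j)B]$ lies between $\Tr[\mu(Y_j)B]$ and $\ell_{Y_j}(B)$, so it tends to $\Tr[\mu(Y)B]$. If $e^{t_jB/2}Y_j\to Y'\in Z$, it follows that $\Psi_{Y'}(e^{tB/2})$ is affine for $t\geq0$. So $B$ fixes $Y'$ by Proposition \ref{convex}. In particular, $B$ fixes $Y$.

Embed the Hilbert scheme equivariantly in a projective space. Choose an invariant affine chart $E_-\oplus E_0\oplus E_+$ containing $Y$, on which $B$ acts linearly with negative, zero and positive weights respectively. Then $Y\in E_0$. Suppose that the $E_+$-component of $Y_j$ is non-zero for infinitely many $j$. Choose $t_j$ so that this component of $e^{t_jB/2}Y_j$ has norm $\eps$. For small $\eps$, a limit point lies in $Z$, as $Z$ is locally closed, and it is not fixed by $B$. This is a contradiction. Hence for large $j$, the point $\lim_BY_j$ is the $E_0$-component of $Y_j$, which tends to $Y$.
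\end{proof}

\subsection{Admissible pairs}

Given an optimal matrix $B_0$, we write $\sigma:=e^{-B_0}/\Tr[e^{-B_0}]$, and $w_j>0$ for its eigenvalues.

\begin{defi}
A pair $(B_0,B)$ is \emph{admissible} for $Y$ if $B_0$ is optimal, $B_0$ is a non-decreasing function of the Hermitian matrix $B$, and $\ell_Y(B)=\Tr[\sigma B]$.
\end{defi}

The second condition says that the filtration of $B$ refines that of $B_0$. It implies $P_B\subset P_{B_0}$.

\begin{lem}\label{lclem}
Let $B_0$ be optimal for $Y$.
\begin{itemize}
\item[(a)] We have $\ell_Y(C)\geq\Tr[\sigma C]$ for every Hermitian $C$ commuting with $B_0$, with equality for $C=B_0$. In particular, $(B_0,B_0)$ is admissible and $e_p(Y)=\sum w_j\log(Nw_j)$.
\item[(b)] For any basis $s'$ adapted to $B_0$, the divisor $D(s'):=\frac1p\sum w_j\dv(s'_j)$ is a complement.
\item[(c)] If $(B_0,B)$ is admissible, there is a valuation $v$ and a constant $a$ such that $v(s'_j)=p(b_j-a)$ for every basis $s'$ adapted to $B$. Moreover, $v$ is an lc place of $D(s')$ for all these bases, and $H_p(v)=\ell_Y(B)+\Lambda(B)$.
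\end{itemize}
\end{lem}
\begin{proof}
Diagonalize $B_0$ and $C$ simultaneously. On diagonal matrices, $\ell_Y$ is convex and positively homogeneous, while $\Lambda$ is smooth with gradient $-\sigma$ at $B_0$. By optimality, $\sigma$ is a subgradient of $\ell_Y$ at $B_0$. This gives (a).

For $g\in P_{B_0}$, the matrix $B_0$ is also optimal for $gY$. Given a valuation $u$, apply (a) to $gY$ with $C={\rm diag}(u(s'_j)/p)$, where $s'=gs$. Proposition \ref{slope} gives $A(u)\geq\ell_{gY}(C)\geq u(D(s'))$, which is (b).

For (c), let $v$ compute $\ell_Y(B)$, and set $a:=\max_j(b_j-v(s_j)/p)$. For any basis $s'$ adapted to $B$, we have $v(s'_j)\geq p(b_j-a)$. So (b) gives
\[
A(v)\geq v(D(s'))\geq\sum w_j(b_j-a)=\ell_Y(B)-a=A(v)\,.
\]
All these inequalities are equalities, and all $w_j$ are positive. This gives the result.
\end{proof}

Any non-zero section belongs to a basis adapted to $B$. So in (c), the filtrations of $v$ and $B$ on $R_p(Y)$ coincide after shifting and scaling.

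\section{Quantized optimal degenerations}\label{degsec}

In this Section, we construct the limit of the iteration by algebraic means.

\subsection{Boundedness at a finite level}

\begin{prop}\label{bounded}
For any $c>0$, there exists $p_1$ with the following property. The $\Q$-Fano varieties $Y$ with the given Hilbert function such that $\delta_p(Y)\geq c$ for some $p\geq p_1$ form a bounded family.
\end{prop}
\begin{proof}
The volume being fixed, boundedness is equivalent to a bound on the Cartier index of $K_Y$. If the statement fails, there are thus $Y_i$ and $p_i\to+\infty$ with $\delta_{p_i}(Y_i)\geq c$ and with Cartier indices tending to infinity. We will contradict Theorem \ref{Birkar}.

Fix $l$, let $s\in R_l(Y_i)$ be non-zero, and set $p:=p_i$ and $j:=\lfloor p/2l\rfloor$. For $i$ large depending on $l$, we have $j\geq p/4l$, and the subspace $s^jR_{p-jl}(Y_i)$ of $R_p(Y_i)$ has dimension at least $2^{-n-1}N_p$. For any valuation $v$, we deduce that $S_p(v)\geq2^{-n-3}v(s)/l$. Hence
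\begin{equation}\label{lctbound}
{\rm lct}(Y_i;\dv(s))\geq c'/l\,,\qquad\text{where}\quad c':=2^{-n-3}c\,.
\end{equation}
For each $l$, only finitely many $i$ are excluded. So there is a sequence $t_l>0$ as in Theorem \ref{Birkar} that works for all $Y_i$.

By \eqref{lctbound}, the multiplicity of $s$ at a smooth point is at most $nl/c'$. If the image of the map defined by $|-lK_{Y_i}|$ had dimension less than $n$, then near a general point the ratios of sections would be functions of $n-1$ coordinates. Counting Taylor coefficients would give $N_l\leq C(n,c)\,l^{n-1}$. We can therefore fix $l$ so that this map is generically finite for all large $i$.

Let $x,y$ be two points where the map is étale onto its image. A suitable sum of $2n$ members of $|-lK_{Y_i}|$ has normal crossings with $n$ branches at $x$, and is not klt at $y$. So $-(2n+1)lK_{Y_i}$ is potentially birational. By \cite[Lem.\,2.3.4]{HMX13}, the system $|-mK_{Y_i}|$ is birational for $m=(2n+1)l-1$. Replacing $m$ by $mI$, Theorem \ref{known}(c) also provides an $m$-complement. Theorem \ref{Birkar} now shows that the $Y_i$ are bounded, a contradiction.
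\end{proof}

From now on, $\cA$ is a bounded family of $\Q$-Fano varieties with the given Hilbert function.

\begin{lem}\label{weights}
There is $c\in(0,1]$ such that for all large and divisible $p$, for all $Y\in\cA$ and all optimal $B_0$, we have $Nw_j\geq c$ for all $j$.
\end{lem}
\begin{proof}
By boundedness, there is $\alpha\in(0,1]$ such that $v(s)\leq mA(v)/\alpha$ for all valuations $v$ and all non-zero $s\in R_m(Y)$. There is also $k_0$ such that $|-k_0K_Y|$ is base point free.

Let $p$ be a large multiple of $k_0$, and let $v$ be attached to $(B_0,B_0)$ by Lemma \ref{lclem}. Choose $s\in R_{k_0}(Y)$ with $v(s)=0$, and a multiple $q$ of $k_0$ in $[\alpha p/4,\alpha p/2]$. On the non-zero elements of $s^{(p-q)/k_0}R_q(Y)$, we have $v\leq pA(v)/2$. This subspace has dimension at least $c_1N$, with $c_1>0$ independent of $p$. Thus
\[
0\geq H_p(v)\geq A(v)+\log\big(c_1e^{-A(v)/2}\big)\,.
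\]
This bounds $A(v)$, hence all the numbers $v(s_j)/p$, uniformly. The result follows, as $w_j$ is proportional to $e^{-v(s_j)/p}$.
\end{proof}

Let $\cB$ be the union of $\cA$ and the family given by Proposition \ref{bounded} for this constant $c$. The pairs $(Y,D)$, with $Y\in\cB$ and $D$ an $I$-complement, form a bounded family. By Noetherian induction, we can fix $k$ such that for all $Y\in\cB$:
\begin{itemize}
\item[(K1)] $-kK_Y$ is very ample, and $\bigoplus_mR_{mk}(Y)$ is generated by $R_k(Y)$;
\item[(K2)] for any $I$-complement $D$, there is a log resolution $\pi$ of $(Y,D)$ and an effective divisor $F$ such that $\pi^*(-kK_Y)-F$ is very ample.
\end{itemize}
These properties pass to multiples of $k$. In the rest of the paper, $p$ is a multiple of $k$, large enough for Proposition \ref{bounded} and Lemma \ref{weights} to apply.

\subsection{Degenerations along admissible pairs}

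\begin{prop}\label{degen}
Let $Y\in Z$ belong to $\cB$, and let $(B_0,B)$ be admissible for $Y$, with $Nw_j\geq c$ for all $j$. Then the valuation $v$ of Lemma \ref{lclem} is special, and $W:=\lim_BY$ is an embedding of $Y_v$. Moreover, $W\in Z$ belongs to $\cB$, we have $e_p(W)=e_p(Y)$, and $B_0$ is optimal for $W$.
\end{prop}
\begin{proof}
We first show that $v$ is special. Let $s'$ be a basis adapted to $B$. As an lc place of $D(s')$, the valuation $v$ is monomial on a log resolution of $D(s')$. The conditions that $D(s')$ be a complement with lc place $v$ then define a rational polytope in the variables $w_j$. So we may perturb the $w_j$ to positive rational numbers. Since any non-zero $s\in R_p(Y)$ belongs to such a basis, we obtain:
\begin{itemize}
\item[$(*)$] for every non-zero $s\in R_p(Y)$, the valuation $v$ is an lc place of a $\Q$-complement larger than a positive multiple of $\dv(s)$.
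\end{itemize}
By Theorem \ref{known}(c), $v$ is an lc place of an $I$-complement $D$. It is then monomial on the resolution $\pi$ of $(Y,D)$ given by (K2) at level $p$. A general member $F'$ of $|\pi^*(-pK_Y)-F|$ is not exceptional and contains no stratum, and $F+F'=\pi^*\dv(s)$ for some $s\in R_p(Y)$. Applying $(*)$ to this section, Theorem \ref{known}(a) shows that $v$ is special.

Next we bound $Y_v$. The space $R_p(Y_v)=\gr_vR_p(Y)$ is graded by the eigenvalues of $B$, and this grading comes from a torus of automorphisms of $Y_v$. A homogeneous basis $\bar s$ lifts to a basis of $R_p(Y)$ adapted to $B$. So $D(\bar s)$ is a complement on $Y_v$, by Lemma \ref{lclem}(c) and Theorem \ref{known}(b). Any basis of $R_p(Y_v)$ adapted to $B$ degenerates under the torus to a homogeneous one. By semicontinuity of log canonical thresholds, it also defines a complement.

Given a valuation $u$ on $Y_v$, choose a basis $s'$ adapted to both $u$ and $B$, and set $c_j:=u(s'_j)/p$. Then
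\begin{equation}\label{ssW}
A(u)\geq\sum w_jc_j\geq c\,S_p(u)\,.
\end{equation}
Thus $\delta_p(Y_v)\geq c$, and $Y_v\in\cB$. By (K1), $R_p(Y_v)$ generates $\bigoplus_mR_{mp}(Y_v)$ and embeds $Y_v$. The ideal of this embedding contains the initial ideal of $Y$ with respect to $B$, and has the same Hilbert polynomial. So this embedding is $W$, and $W\in Z$.

Finally, \eqref{ssW} and Jensen's inequality give
\[
H_p(u)\geq\sum w_jc_j+\log\Big(\frac1N\sum e^{-c_j}\Big)\geq-\sum w_j\log(Nw_j)=-e_p(Y)\,,
\]
so that $e_p(W)\leq e_p(Y)$. On the other hand, the slope $\ell_{e^{tB/2}Y}(B_0)$ equals $\ell_Y(B_0)$ for all $t$, since $e^{tB/2}\in P_{B_0}$. Slopes are lower semicontinuous on $Z$ by Lemma \ref{cont}, so $\ell_W(B_0)\leq\ell_Y(B_0)$. Hence $e_p(W)=e_p(Y)$, and $B_0$ is optimal for $W$.
\end{proof}

\subsection{Existence and uniqueness of the quantized soliton}

For a Hermitian matrix $B$, let $T_B\subset G$ be the smallest algebraic torus whose Lie algebra contains $B$ and ${\rm Id}$. Let $\ft_B$ be the Hermitian part of this Lie algebra, and call $\dim T_B$ the \emph{rank} of $B$. The torus $T_B$ is central in $L_B$ and preserves $\lim_BY$.

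Let $X\in\cA$. Among all embeddings of $X$ in $Z$ and all admissible pairs $(B_0,B)$ for them, we call \emph{maximal} those for which the rank of $B$ is largest. They exist by Proposition \ref{monotone} and Lemma \ref{lclem}(a).

\begin{theorem}\label{soliton}
Let $X\in\cA$ be embedded in $Z$. The set
\[
\big\{\,Y\in Z\cap\overline{GX}~\big|~\Ent(Y)=e_p(X)\,\big\}
\]
is a single $U$-orbit, made of fixed points of $\TT$. For any maximal pair $(B_0,B)$, we have $B_0\in\ft_B$, and this orbit contains a point $X_p\in L_B\cdot\lim_BX$ with $\mu(X_p)=\sigma$.
\end{theorem}
\begin{proof}
We can assume that $(B_0,B)$ is a maximal pair for the given embedding. Set $W:=\lim_BX$. Proposition \ref{degen} applies by Lemma \ref{weights}. Thus $\ell_W(C)\geq\Tr[\sigma C]$ for every Hermitian $C$ commuting with $B$.

\emph{Step 1: equality holds only for $C\in\ft_B$.} Assume equality, and set $B':=B+\eps C$ with $\eps>0$ small. By \eqref{slopelim}, we have $\ell_W(B)=\ell_X(B)=\Tr[\sigma B]$. So $\ell_W(B')\leq\Tr[\sigma B']$ by convexity, and $(B_0,B')$ is admissible for $W$. By Proposition \ref{degen} applied to $W$, the point $W':=\lim_{B'}W=\lim_CW$ lies in $Z$. For small $\eps$, the linear action on Hilbert points shows that $W'=\lim_{B'}X$. By \eqref{slopelim} again,
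\[
\ell_X(B')=\Tr[\mu(W')B']=\ell_W(B')=\Tr[\sigma B']\,.
\]
So $(B_0,B')$ is admissible for $X$. For all but countably many $\eps$, the space $\ft_{B'}$ contains $B$ and $C$. Maximality then gives $C\in\ft_B$. Taking $C=B_0$, we get $B_0\in\ft_B$.

\emph{Step 2: existence.} On $L_B$, consider
\[
\Psi^\sigma(g):=\Psi_W(g)-\Tr[\sigma\log(g^*g)]\,.
\]
The second term is additive in $g$, since $\sigma$ is scalar on the eigenspaces of $B$. So the derivative of $\Psi^\sigma(e^{tC/2}g)$ at $t=0$ is $\Tr[(\mu(gW)-\sigma)C]$, and the slope of $\Psi^\sigma(e^{tC/2})$ at infinity is $\ell_W(C)-\Tr[\sigma C]\geq0$.

For $C\in\ft_B$, the function $\Psi^\sigma(e^{tC/2})$ is affine with non-negative slope in both directions, so it vanishes. Hence $\Psi^\sigma$ is invariant under $T_B$. On the orthogonal complement of $\ft_B$, the slopes are positive by Step 1. By convexity and compactness of the unit sphere, there are $\kappa,\kappa'>0$ such that
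\begin{equation}\label{coercive}
\Psi^\sigma(e^{C/2})\geq\kappa\|C\|-\kappa'\qquad\text{for all}\quad C\perp\ft_B\,.
\end{equation}
So $\Psi^\sigma$ has a minimum, which gives a point $X_p\in L_BW$ where $\mu(X_p)-\sigma$ is orthogonal to the Lie algebra of $L_B$. But $\mu(X_p)$ commutes with $B$, because the unitary matrices $e^{\sqrt{-1}tB}$ preserve $X_p$. Hence $\mu(X_p)=\sigma$. It follows that $\Ent(X_p)=e_p(X)$, and that $X_p$ is fixed by $\TT$, as $B_0\in\ft_B$.

\emph{Step 3: uniqueness.} Let $Y\in Z\cap\overline{GX}$ satisfy $\Ent(Y)=e_p(X)$. Since $G=UP_B$, we can assume after a unitary transformation that $Y=\lim q_jX$ with $q_j\in P_B$. Then $\ell_{q_jX}(B_0)=\ell_X(B_0)$, so $\Tr[\mu(Y)B_0]\leq\ell_X(B_0)$. By optimality of $B_0$, equality holds in \eqref{Klein} for $Y$ and $B_0$. Thus $\mu(Y)=\sigma$.

Now $\ell_{q_jX}(B)=\Tr[\sigma B]=\Tr[\mu(Y)B]$. By Lemma \ref{absorb}, $Y$ is the limit of the points $Y_j:=\lim_B(q_jX)\in L_BW$. Write $Y_j=u_je^{C_j/2}W$ with $u_j\in U\cap L_B$ and $C_j\perp\ft_B$. By convexity,
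\[
\Psi^\sigma(e^{C_j/2})\leq\|\mu(Y_j)-\sigma\|\,\|C_j\|\,.
\]
Since $\mu(Y_j)\to\sigma$, the estimate \eqref{coercive} shows that $C_j$ is bounded. So $Y\in L_BW$, and we can write $Y=ue^{C/2}X_p$ with $u\in U\cap L_B$ and $C$ Hermitian. The function $\Psi_{X_p}(e^{tC/2})$ has derivative $\Tr[\sigma C]$ at both $t=0$ and $t=1$. By Proposition \ref{convex}, $C$ fixes $X_p$, so that $Y=uX_p$.
\end{proof}

\section{Asymptotics of the quantized Futaki invariants}\label{futsec}

In this Section, we compare different levels $p$ by reading all degenerations at the fixed level $k$.

\subsection{Charts}

Let $Y\in Z_k$, and consider the weight polytope of its Hilbert point under the diagonal torus. For a closed cone $\Sigma$ of the normal fan, the limit $W=\lim_\eta Y$ is the same for all $\eta$ in the relative interior of $\Sigma$. We call $(Y,\Sigma)$ a \emph{chart} with \emph{central fibre} $W$ if $W$ lies in $Z_k$ and satisfies (K1).

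The span $\ft$ of $\Sigma$ is the real Lie algebra of a torus acting on $W$. For $\zeta\in\ft$ and a multiple $m$ of $k$, write $L_\zeta$ for the action of its canonical lift on $R_m(W)$, and set
\begin{equation}\label{fmdef}
f_m(\zeta):=\log\Big(\frac1{N_m}\Tr\big[e^{-L_\zeta/m}\big]\Big)\,.
\end{equation}
We work modulo scalar matrices, which act trivially. Up to sign conventions and a positive factor, $df_m(\zeta)$ is the quantized Futaki invariant of \cite{BW14,Ioo22}.

For any $\eta\in\Sigma$, the point $\lim_\eta Y$ has $W$ in its orbit closure, so it lies in $Z_k$. It is therefore the degeneration of $Y$ along a special valuation $v_\eta$. Monomials which form a basis of $R_m(W)$ also form a basis of $R_m(Y)$, adapted to all the $v_\eta$, and $L_\eta$ has weights $v_\eta(s_j)-mA(v_\eta)$. Hence
\begin{equation}\label{H=f}
H_m(v_\eta)=f_m(\eta)\quad\text{and}\quad A(v_\eta)-S_m(v_\eta)=df_m(0)\,\eta\qquad\text{for}\quad\eta\in\Sigma\,.
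\end{equation}
Conversely, let $v$ be special, with $Y_v$ satisfying (K1). In a basis of $R_k(Y)$ adapted to $v$, we have $v=v_\eta$ for some $\eta$ in the relative interior of the cone of a chart.

The \emph{type} of a chart consists of $\Sigma$ and of the characters of the $R_m(W)$. \emph{There are finitely many types.} Indeed, there are finitely many weight polytopes, the fixed locus of a torus in $Z_k$ has finitely many connected components, and the characters are constant on each of them.

\begin{lem}\label{analytic}
For each type, $f_m(\zeta)$ is the restriction of a real analytic function of $(1/m,\zeta)$ defined near $\{0\}\times\ft$. Its value $f$ at $1/m=0$ is proper with positive definite Hessian. For large $m$, the function $f_m$ is proper and strictly convex. Its minimizer $\xi_m$ is analytic in $1/m$, and tends to the minimizer $\xi_\infty$ of $f$.
\end{lem}
\begin{proof}
Let $r:=N_k$, and take an equivariant free resolution of the coordinate ring of $W$. It expresses the trace in \eqref{fmdef} as an integer combination of terms
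\[
e^{-y_0/m}\,h_{m/k-d}\big(e^{-y_1/m},\dots,e^{-y_r/m}\big)\,,
\]
where the $y_i$ are linear forms in $\zeta$, and $h_j$ is the complete symmetric polynomial of degree $j$. In the residue formula
\[
h_j(x_1,\dots,x_r)=\frac1{2\pi\sqrt{-1}}\oint\frac{z^{j+r-1}\,dz}{\prod(z-x_i)}\,,
\]
substitute $z=e^{-y/m}$. Each term is then $m^{r-1}$ times an analytic function of $(1/m,\zeta)$. The sum has exact order $m^n$, as does the polynomial $N_m$. This proves analyticity.

The function $f$ is the logarithm of the Laplace transform of the Duistermaat-Heckman measure. The origin is interior to the support of this measure, since $W$ is klt. So $f$ is proper with positive definite Hessian. The rest follows from the implicit function theorem and the strict convexity of $f_m$.
\end{proof}

We will repeatedly use that an analytic function of $1/p$ has constant sign for large $p$. Since there are finitely many types, the thresholds on $p$ below are uniform.

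\subsection{Optimal charts}

Let $X\in\cA$. We call a chart of some embedding of $X$ \emph{$p$-optimal} if $\xi_p\in\Sigma$ and $f_p(\xi_p)=-e_p(X)$.

\begin{prop}\label{optchart}
For large $p$, there exists a $p$-optimal chart. If $\dim\Sigma$ is maximal among such charts, then the central fibre $W$ is isomorphic to the variety $X_p$ of Theorem \ref{soliton}, which is balanced relative to $\xi_p$.
\end{prop}
\begin{proof}
Let $(B_0,B)$ be a maximal pair, and set $B_t:=B_0+t(B-B_0)$ for $t\in(0,1]$. By convexity and Lemma \ref{lclem}(a), the pair $(B_0,B_t)$ is admissible. For generic $t$, it is maximal. By Proposition \ref{degen}, its valuation is special with degeneration in $\cB$. It is thus of the form $v_{\eta_t}$ in a chart, whose cone has dimension at least the rank of $B$ (counting scalars in both).

Choose a sequence $t\to0$ along which the type is constant. The central fibres $W_t$ satisfy $e_p(W_t)=e_p(X)$. Applying \eqref{epdef} on $W_t$ to the valuations induced by $\ft$, we get $f_p\geq-e_p(X)$ on $\ft$. On the other hand, by Lemma \ref{lclem}(c),
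\[
f_p(\eta_t)=\Tr[\sigma B_t]+\Lambda(B_t)\longrightarrow-e_p(X)\,.
\]
So $\eta_t\to\xi_p$. As $\Sigma$ is closed, these charts are $p$-optimal.

Conversely, take any $p$-optimal chart. Embed $X$ in $Z_p$ by monomials forming a basis of $R_p(W)$, so that each $L_\zeta$ is a diagonal matrix. Set $B_0':=L_{\xi_p}/p$ and $B':=L_\eta/p$, where $\eta$ is a generic point of $\Sigma$ close to $\xi_p$. Then $B_0'$ is a non-decreasing function of $B'$, the rank of $B'$ is $\dim\Sigma$, and $\lim_{B'}X$ is an embedding of $W$.

Proposition \ref{slope}, applied with $v_{\xi_p}$ and $v_\eta$, gives $\ell_X(B_0')\leq0$ and $\ell_X(B')\leq0$. Since $\Lambda(B_0')=f_p(\xi_p)=-e_p(X)$, the matrix $B'_0$ is optimal. Let $\sigma'$ be the associated density matrix. The equation $df_p(\xi_p)=0$ gives $\Tr[\sigma'B']=0$, so $(B_0',B')$ is admissible by Lemma \ref{lclem}(a). If $\dim\Sigma$ is maximal, this pair is maximal by the first part of the proof. Theorem \ref{soliton} then gives the result.
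\end{proof}

\section{Proof of the main Theorems}\label{proofsec}

\subsection{Convergence of the iteration}

\begin{prop}\label{conv}
For any $X\in\cA$ embedded in $Z$, the iterates $\TT^m(X)$ converge modulo $U$ to the point $X_p$ of Theorem \ref{soliton}.
\end{prop}
\begin{proof}
Set $e:=e_p(X)$ and $\mathcal S:=Z\cap\overline{GX}$. The space $\mathcal S$ is locally compact, and $\TT$ and $\Ent$ are continuous on it by Lemma \ref{cont}. We have $\Ent\geq e$ on $\mathcal S$, with equality exactly on $UX_p$.

Let $\mathcal U$ be any compact neighbourhood of $UX_p$ in $\mathcal S$. As $\TT$ fixes $UX_p$ pointwise, there is an open neighbourhood $\mathcal U'\subset\mathcal U$ with $\TT(\mathcal U')\subset\mathcal U$. By compactness, $\Ent\geq e+\eps$ on $\mathcal U\setminus\mathcal U'$ for some $\eps>0$. Then
\[
\mathcal V:=\mathcal U\cap\{\Ent<e+\eps\}=\mathcal U'\cap\{\Ent<e+\eps\}
\]
is open and closed in $\{\Ent<e+\eps\}$. It is preserved by $\TT$, by \eqref{sandwich}.

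Since $\mathcal V$ is a neighbourhood of $X_p$, it meets $GX$. Choose a path $\gamma$ in $GX$ from $X$ to a point of $\mathcal V$. By Proposition \ref{monotone} and Dini's theorem, $\Ent<e+\eps$ along the whole path $\TT^m(\gamma)$ for all large $m$. This path has one end in $\mathcal V$, so it is contained in $\mathcal V$. Hence $\TT^m(X)\in\mathcal U$ for all large $m$.
\end{proof}

\subsection{Comparison with the Kähler-Ricci flow}

\noindent\textbf{Proof of Theorem \ref{mainth}.}
Take $\cA=\{X\}$. Among the finitely many types of charts of $X$, the set of those with $\xi_p\in\Sigma$ is independent of large $p$, by Lemma \ref{analytic}. For these types, \eqref{H=f} gives $f_p(\xi_p)\geq-e_p(X)$, and equality holds for at least one of them by Proposition \ref{optchart}. The $p$-optimal types are thus those which minimize $f_p(\xi_p)$ in this set. As these values are analytic in $1/p$, the $p$-optimal types are independent of large $p$.

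Fix a chart of such a type with $\dim\Sigma$ maximal. Let $X^\flat$ be its central fibre and $T$ its torus. Propositions \ref{optchart} and \ref{conv} give (i), and Lemma \ref{analytic} gives the power series for $\xi_p$.

Since $\Sigma$ is closed, $\xi_\infty\in\Sigma$. With $v_\infty$ as in Theorem \ref{twostep}, we have
\[
H(v_{\xi_\infty})=f(\xi_\infty)=-\lim_{p\to+\infty}e_p(X)\leq\lim_{p\to+\infty}H_p(v_\infty)=H(v_\infty)\,.
\]
So $v_{\xi_\infty}=v_\infty$ by uniqueness, and $\lim_{\xi_\infty}X=X_{v_\infty}$. A rational point $\eta$ in the relative interior of $\Sigma$ defines an equivariant special test configuration of $X_{v_\infty}$ with central fibre $X^\flat$. Its modified Futaki invariant is proportional to $df(\xi_\infty)\,\eta=0$. Theorem \ref{twostep} now gives (ii).
\qed

\medskip
\noindent\textbf{Proof of Corollary \ref{corintro}.}
A relative balanced embedding of $X$ is a fixed point of $\TT$, so its existence forces $X\simeq X^\flat$ by (i). The converse is also contained in (i), and K-semistability follows from (ii). If $X$ carries a soliton, then $X_\infty\simeq X$. In this case $X$ and $X^\flat$ lie in the closure of each other's orbit in a common Hilbert scheme, so they are isomorphic.
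\qed

\subsection{Compactness and moduli}

We recall the K-moduli theorem (see \cite{LXZ22,Xu25}). The K-semistable varieties with the given Hilbert function form a bounded family. For large and divisible $p$, they form an open subset $Z^K\subset Z_p$, which has a projective good quotient $Z^K\to M^K$.

\medskip
\noindent\textbf{Proof of Theorem \ref{modth}.}
Let $\cA$ be the family of these K-semistable varieties. By \cite{BLZ22,LXZ22}, each K-unstable $Y\in\cB$ has a special valuation $v$ with $A(v)<S(v)$, such that $Y_v$ has the same stability threshold as $Y$. These $Y_v$ are bounded by \cite{Jia20}. We replace $k$ by a multiple so that they satisfy (K1). Set
\[
Z^{ss}:=\{\,Y\in Z_p~|~e_p(Y)=0\,\}\,.
\]
This set contains all balanced points, as these have entropy zero.

\emph{Step 1: $Z^{ss}\subset Z^K$.} If $e_p(Y)=0$, then $B_0=0$ is optimal. So $\delta_p(Y)\geq1$ by Lemma \ref{lclem}(b), and $Y\in\cB$. If $Y$ were K-unstable, it would have a chart in which $f$ takes a negative value on $\Sigma$. For $p$ large, uniformly in the type, so would $f_p$. This contradicts $e_p(Y)=0$ by \eqref{H=f}.

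\emph{Step 2: a numerical criterion.} We claim that $Y\in Z^K$ lies in $Z^{ss}$ if and only if
\begin{equation}\label{HM}
df_p(0)\geq0\ \text{ on }\Sigma\,,\quad\text{for all charts of $Y$ with K-semistable central fibre.}
\end{equation}
Necessity follows from \eqref{H=f} and $f_p(0)=0$. Conversely, assume that $e_p(Y)>0$, and take a $p$-optimal chart. Then $\xi_p\in\Sigma$ and $f_p(\xi_p)<0$, so that $df_p(0)\,\xi_p<0$ by convexity. For $p$ large, uniformly in the type, the conditions $\xi_p\in\Sigma$ and $f_p(\xi_p)<0$ persist at all higher levels. So $\xi_\infty\in\Sigma$ and $H(v_{\xi_\infty})\leq0$. As $Y$ is K-semistable, this forces $\xi_\infty=0$. Thus $df(0)=0$, and the central fibre is K-semistable by Theorem \ref{twostep}. So \eqref{HM} fails, which proves the claim.

\emph{Step 3: the moduli space.} By \eqref{H=f}, the number $df_p(0)\,\eta$ is a fixed multiple of the weight of $\eta$ on the line $\det R_p(W)$. So \eqref{HM} is the Hilbert-Mumford criterion relative to the affine morphism $Z^K\to M^K$, for the line bundle $\det R_p$ or its dual, depending on the sign convention. By relative GIT \cite{GHH15}, $Z^{ss}$ is open and has a good quotient $\pi:Z^{ss}\to M$, with $M$ projective over $M^K$.

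Condition \eqref{HM} can be checked on finitely many generators of each cone. By Lemma \ref{analytic}, it is thus independent of large $p$. So $Z^{ss}$ defines the same open substack of the reduced K-moduli stack for all large $p$, and $M$ does not depend on $p$. A K-stable variety has no non-trivial degeneration in $Z^K$, so $M\to M^K$ is an isomorphism over the K-stable locus.

\emph{Step 4: balanced points.} By Theorem \ref{soliton}, the closure of any orbit in $Z^{ss}$ contains exactly one $U$-orbit of balanced points. Each fibre of $\pi$ contains a unique closed orbit, which lies in the closure of all the others. So $\pi$ induces a continuous bijection from the $U$-orbits of balanced points to $M$, and balanced points have closed orbits. It remains to prove compactness.

Let $Y_j$ be balanced. Passing to a subsequence, we can assume that $\pi(Y_j)\to\pi(Y)$ with $Y$ balanced. The image under $\pi$ of a neighbourhood of a point with closed orbit is a neighbourhood of its image \cite{Nee85}. So there are $Y_j'\to Y$ with $\pi(Y_j')=\pi(Y_j)$. By Proposition \ref{conv}, the iterates of $Y'_j$ converge to $UY_j$.

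Choose a compact neighbourhood $\mathcal U$ of $UY$ in $Z^{ss}$, invariant under $U$, and an open neighbourhood $\mathcal U'\subset\mathcal U$ with $\TT(\mathcal U')\subset\mathcal U$. Suppose that the iterates of $Y_j'$ leave $\mathcal U'$ for infinitely many $j$. We then get points of $\mathcal U\setminus\mathcal U'$ lying over $\pi(Y_j)$, with entropy at most $\Ent(Y'_j)$, which tends to $0$. A limit point is balanced, lies over $\pi(Y)$ and is not in $UY$, which is impossible. Hence $Y_j\in\mathcal U$ for large $j$. The set of balanced points is closed in $Z$, so it is compact, and the bijection above is a homeomorphism.
\qed

\begin{thebibliography}{BBEGZ19}\small
\bibitem[AK00]{AK00} D. Abramovich and K. Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. 139 (2000).
\bibitem[Bam18]{Bam18} R. Bamler, \emph{Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math. 188 (2018).
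\bibitem[Ber13]{Ber13} R. Berman, \emph{Relative Kähler-Ricci flows and their quantization}, Anal. PDE 6 (2013).
\bibitem[BBEGZ19]{BBEGZ19} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Kähler-Einstein metrics and the Kähler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem[BBGZ13]{BBGZ13} R. Berman, S. Boucksom, V. Guedj and A. Zeriahi, \emph{A variational approach to complex Monge-Ampère equations}, Publ. Math. IHÉS 117 (2013).
\bibitem[BW14]{BW14} R. Berman and D. Witt Nyström, \emph{Complex optimal transport and the pluripotential theory of Kähler-Ricci solitons}, arXiv:1401.8264.
\bibitem[Ber15]{Ber15} B. Berndtsson, \emph{A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in Kähler geometry}, Invent. Math. 200 (2015).
\bibitem[Bir19]{Bir19} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019).
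\bibitem[BLX22]{BLX22} H. Blum, Y. Liu and C. Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. 171 (2022).
\bibitem[BLXZ23]{BLXZ23} H. Blum, Y. Liu, C. Xu and Z. Zhuang, \emph{The existence of the Kähler-Ricci soliton degeneration}, Forum Math. Pi 11 (2023).
\bibitem[BLZ22]{BLZ22} H. Blum, Y. Liu and C. Zhou, \emph{Optimal destabilization of K-unstable Fano varieties via stability thresholds}, Geom. Topol. 26 (2022).
\bibitem[CSW18]{CSW18} X. Chen, S. Sun and B. Wang, \emph{Kähler-Ricci flow, Kähler-Einstein metric, and K-stability}, Geom. Topol. 22 (2018).
\bibitem[CW20]{CW20} X. Chen and B. Wang, \emph{Space of Ricci flows (II), Part B}, J. Differential Geom. 116 (2020).
\bibitem[DS20]{DS20} R. Dervan and G. Székelyhidi, \emph{The Kähler-Ricci flow and optimal degenerations}, J. Differential Geom. 116 (2020).
\bibitem[Don09]{Don09} S. Donaldson, \emph{Some numerical results in complex differential geometry}, Pure Appl. Math. Q. 5 (2009).
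\bibitem[DS14]{DS14} S. Donaldson and S. Sun, \emph{Gromov-Hausdorff limits of Kähler manifolds and algebraic geometry}, Acta Math. 213 (2014).
\bibitem[GRS21]{GRS21} V. Georgoulas, J. Robbin and D. Salamon, \emph{The moment-weight inequality and the Hilbert-Mumford criterion}, Lecture Notes in Math. 2297, Springer, 2021.
\bibitem[GHH15]{GHH15} M. Gulbrandsen, L. Halle and K. Hulek, \emph{A relative Hilbert-Mumford criterion}, Manuscripta Math. 148 (2015).
\bibitem[HMX13]{HMX13} C. Hacon, J. McKernan and C. Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. 177 (2013).
\bibitem[HL24]{HL24} J. Han and C. Li, \emph{Algebraic uniqueness of Kähler-Ricci flow limits and optimal degenerations of Fano varieties}, Geom. Topol. 28 (2024).
\bibitem[Has23]{Has23} Y. Hashimoto, \emph{Anticanonically balanced metrics and the Hilbert-Mumford criterion for the $\delta_m$-invariant of Fujita-Odaka}, Ann. Global Anal. Geom. 64 (2023).
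\bibitem[HS24]{HS24} H. Hirai and K. Sakabe, \emph{Gradient descent for unbounded convex functions on Hadamard manifolds and its applications to scaling problems}, Proc. FOCS 2024.
\bibitem[His]{His} T. Hisamoto, \emph{Quantization of the Kähler-Ricci flow and optimal destabilizer for a Fano manifold}, arXiv preprint.
\bibitem[Ioo22]{Ioo22} L. Ioos, \emph{Balanced metrics for Kähler-Ricci solitons and quantized Futaki invariants}, J. Funct. Anal. 282 (2022).
\bibitem[Jia20]{Jia20} C. Jiang, \emph{Boundedness of $\Q$-Fano varieties with degrees and alpha-invariants bounded from below}, Ann. Sci. Éc. Norm. Supér. 53 (2020).
\bibitem[LWX21]{LWX21} C. Li, X. Wang and C. Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. 34 (2021).
\bibitem[LXZ22]{LXZ22} Y. Liu, C. Xu and Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. 196 (2022).
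\bibitem[Nee85]{Nee85} A. Neeman, \emph{The topology of quotient varieties}, Ann. of Math. 122 (1985).
\bibitem[RTZ21]{RTZ21} Y. Rubinstein, G. Tian and K. Zhang, \emph{Basis divisors and balanced metrics}, J. Reine Angew. Math. 778 (2021).
\bibitem[ST19]{ST19} S. Saito and R. Takahashi, \emph{Stability of anti-canonically balanced metrics}, Asian J. Math. 23 (2019).
\bibitem[Tak15]{Tak15} R. Takahashi, \emph{Asymptotic stability for Kähler-Ricci solitons}, Math. Z. 281 (2015).
\bibitem[WX14]{WX14} X. Wang and C. Xu, \emph{Nonexistence of asymptotic GIT compactification}, Duke Math. J. 163 (2014).
\bibitem[Xu25]{Xu25} C. Xu, \emph{K-stability of Fano varieties}, Cambridge University Press, 2025.
\end{thebibliography}
\end{document}
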